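\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\theoremstyle{definition}
\newtheorem{rem}{Remark}

\begin{document}

\title{Kato's eigenvalue inequality for non-self-adjoint trace class perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If $A$ is self-adjoint and $K$ is any trace class operator, the distances from
the eigenvalues of $A+K$ to the spectrum of $A$ add up to at most $24\|K\|_1$.
This answers a question of Hansmann and proves his conjecture on the zeros of
Cauchy transforms.
\end{abstract}
\bigskip

\section{Introduction}

This paper deals with a question of M.~Hansmann \cite{H2} about operators
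\begin{equation}
B=A+K
\end{equation}
in a Hilbert space, where $A$ is self-adjoint and $K$ is compact but need not be
self-adjoint. He proved, for bounded $A$ and every $\gamma>1$, that the
eigenvalues of $B$ obey
\begin{equation}\label{kato}
\sum_j \dist(\lambda_j,\sigma(A))^\gamma\leq C_\gamma \Tr|K|^\gamma .
\end{equation}
For self-adjoint $K$ this is a theorem of Kato \cite{K}, which holds with
$C_\gamma=1$ and includes $\gamma=1$. Hansmann's constant diverges as
$\gamma\to1$, and he asked whether \eqref{kato} is true for general trace class
perturbations, that is, for $\gamma=1$. We are not aware of any answer since.

We show that it is true. In fact, the distances in \eqref{kato} are weakly
majorized by a universal multiple of the singular values of $K$, so there is a
corresponding bound in every symmetrically normed ideal.

Throughout, $A$ may be unbounded. By $\lambda_1,\lambda_2,\dots$ we mean the
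eigenvalues of $B$ in $\C\setminus\sigma(A)$, in any order. Each is listed as
often as its algebraic multiplicity, the dimension of
$\bigcup_k\ker(B-\lambda)^k$, indicates. The singular values of $K$ are
$s_1(K)\geq s_2(K)\geq\dots$, and $\|K\|_\gamma^\gamma=\Tr|K|^\gamma$. We write
$\Re B=(B+B^*)/2$ and $\Im B=(B-B^*)/2i$.

Let us summarize what was known. For matrices, \eqref{kato} is due to Kahan
\cite{Ka} if $\gamma=2$, and it follows from work of Gil' \cite{G} if
$\gamma>1$. For $\gamma\neq2$ the proofs in \cite{G,H2} rest on Matsaev's
inequality between the real and imaginary parts of a Volterra operator. That
inequality is false in the trace class, and its best constant (recently
determined in \cite{L}) is unbounded as $\gamma\to1$ and as $\gamma\to\infty$.
For $\gamma=1$, \eqref{kato} holds if $\sigma(A)$ is replaced by its convex hull
\cite{H1}, but this gives no information on real eigenvalues in gaps. When
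$\sigma(A)$ consists of finitely many intervals, complex analysis gives a bound
for trace class $K$ with the power $2+\varepsilon$ of the distance, a weight at
the band edges, and a constant depending on $\sigma(A)$; see \cite{GK1} and also
\cite{BGK}.

Our approach comes from the paper of Frank, Laptev, Lieb and Seiringer
\cite{FLLS} on complex potentials. They put finitely many eigenvalues of a
non-self-adjoint operator in triangular form and use a Slater determinant to
bound an eigenvalue sum by the trace of a function of the real part of the
operator. Their functions are convex, whereas $\dist(\cdot,\sigma(A))$ is not
convex once $\sigma(A)$ has a gap. We replace the distance by a comparable
\emph{subharmonic} function. For this function a comparison with the real part
survives, with an error controlled by the trace norm of the imaginary part.

The main result is

\begin{thm}[Sums of distances]\label{main}
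Let $A$ be self-adjoint and $K$ compact. Any $N$ entries
$\lambda_1,\dots,\lambda_N$ of the list of eigenvalues of $A+K$ satisfy the
following bounds.
\begin{enumerate}
\item For the distances,
\begin{equation}\label{main1}
\sum_{j=1}^N\dist(\lambda_j,\sigma(A))\leq 24\sum_{j=1}^N s_j(K).
\end{equation}
\item For their squares,
\begin{equation}\label{main2}
\sum_{j=1}^N\dist(\lambda_j,\sigma(A))^2\leq 2\sum_{j=1}^N s_j(K)^2.
\end{equation}
\end{enumerate}
\end{thm}

The substance of the theorem is part 1. Part 2 is Kahan's argument, carried out
on an invariant subspace. From the theorem we deduce

\begin{cor}\label{sums}
\begin{enumerate}
\item Inequality \eqref{kato} holds for all $\gamma\geq1$ with
$C_\gamma=24^\gamma$. For $\gamma\geq2$ it holds with $C_\gamma=2^{\gamma/2}$.
\item Let $H_0=-d^2/dx^2+U$ in $L^2(\R)$ with $0\leq U\in L^1_{\rm loc}(\R)$,
and let $V\in L^1(\R)$ be complex-valued. Let $\lambda_j$ be the eigenvalues of
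the form sum $H_0+V$ outside $\sigma(H_0)$, and put
$d_j=\dist(\lambda_j,\sigma(H_0))$. Then, for $\omega>0$ with
$\sqrt\omega\geq\int|V|\,dx$,
\begin{equation}\label{schr}
\sum_j\frac{d_j}{(\omega+|\lambda_j|+d_j)^2}
\leq\frac{12}{\omega^{3/2}}\int_\R|V(x)|\,dx .
\end{equation}
\end{enumerate}
\end{cor}

Thus $C_\gamma^{1/\gamma}$ can be taken bounded on $[1,\infty)$, while in
\cite{H2} it tends to infinity at both ends. The constant $2^{\gamma/2}$ is
smaller than that of \cite{H2} for every $\gamma>2$. Nothing is assumed about
the gaps of $\sigma(H_0)$ in \eqref{schr}. Bounds of this kind based on
\eqref{kato} with $\gamma>1$ appear in \cite{GK2}.

We do not know the best constant in \eqref{main1}. It is at least $2$, by the
example $A=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$,
$B=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ from \cite{H2}.

\begin{rem}
The range $\gamma\geq1$ is optimal. Let $A={\rm diag}(1,\dots,n)$. The numbers
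$j+\frac12$, $1\leq j\leq n$, interlace its eigenvalues, so they are the
eigenvalues of $A+K$ for some $K\geq0$ of rank one, and $\Tr K=n/2$. Then
\eqref{kato} reads $n\leq C_\gamma n^\gamma$, which fails for $\gamma<1$ and
large $n$.
\end{rem}

\begin{rem}
For self-adjoint $K$ one can even pair the eigenvalues of $A$ and $B$ so that the
differences are summable \cite{K}. This is impossible here. Let
$Qf(x)=\int_0^xf(t)\,dt$ in $L^2(0,1)$, and take $A=\Im Q$, $B=-iQ$. Then $B-A$
has rank one and $\sigma(B)=\{0\}$, but $A$ has the eigenvalues
$1/((2k-1)\pi)$, $k\in\mathbb Z$. So a proof of \eqref{main1} must treat $A$ and
$B$ differently.
\end{rem}

Our second theorem concerns analytic functions. The zeros in the unit disk of the
Cauchy transform of a measure on the circle $\T$ satisfy the Blaschke condition
$\sum(1-|w_j|)<\infty$. It was conjectured in \cite{H2} that $1-|w_j|$ can be
replaced by the distance from $w_j$ to the support of the measure, and this was
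proved there for every power of the distance larger than one.

\begin{thm}[Zeros of Cauchy transforms]\label{zeros}
Let $\mu$ be a non-zero finite complex Borel measure with total variation
$\|\mu\|$. Zeros are counted according to their order.
\begin{enumerate}
\item If $\mu$ is a measure on $\R$, the zeros $z_j\in\C\setminus\supp\mu$ of
$1+\int(t-z)^{-1}d\mu(t)$ satisfy
\begin{equation}\label{zeros1}
\sum_j\dist(z_j,\supp\mu)\leq24\,\|\mu\| .
\end{equation}
\item If $\mu$ is a measure on $\T$ and
$h(w)=\int(1-\overline\zeta w)^{-1}d\mu(\zeta)$ does not vanish identically in
the unit disk, then its zeros $w_j$ in the disk satisfy
\begin{equation}\label{zeros2}
\sum_j\dist(w_j,\supp\mu)<\infty .
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
Two ingredients of the proof have well-known relatives. Up to normalization, the
subharmonic function that we use over each gap is Burkholder's function for the
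weak-type inequality for martingale transforms \cite{B}. Lemma \ref{resolvent}
belongs to the weak-type estimates for operator-valued Herglotz functions, which
for boundary values go back to Naboko \cite{N}. We give the proof of the version
we need.
\end{rem}


\section{Proof of Theorem \ref{main}}

The comparison with the real part, which takes the place of Lemma 1 of
\cite{FLLS}, is the following.

\begin{lem}\label{core}
Let $B$ be an $n\times n$ matrix, let $\lambda_1,\dots,\lambda_n$ be all its
eigenvalues, and let $E\subset\R$ be finite and non-empty. Then
\begin{equation}\label{coreeq}
\sum_{j=1}^n\dist(\lambda_j,E)\leq 2\Tr\dist(\Re B,E)+8e\,\|\Im B\|_1 .
\end{equation}
\end{lem}

To estimate the error term we need a bound on resolvents along an arbitrary graph
over the real line.

\begin{lem}\label{resolvent}
Let $S$ and $G$ be Hermitian $n\times n$ matrices and $M(z)=G(S-z)^{-1}G$. For
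every measurable $\delta:\R\to[0,\infty)$,
\begin{equation}\label{reseq}
\int_\R\log\det(1+M^*M)\big|_{z=x+i\delta(x)}\,dx\leq4\pi e\Tr G^2 .
\end{equation}
\end{lem}

\begin{proof}
If $\Im z\geq0$ and $z\notin\sigma(S)$, then $\Im M(z)\geq0$. For $t>0$ the
matrix $t-iM(z)$ therefore has real part at least $t$, and its inverse has norm
at most $1/t$. Put
\begin{equation*}
F_t(z)=1-t\,(t-iM(z))^{-1}=-iM(z)\,(t-iM(z))^{-1}.
\end{equation*}
This function is rational and bounded in the upper half-plane, so it has no poles
in the closed upper half-plane. At infinity, $F_t(z)=iG^2/(tz)+O(|z|^{-2})$.

For real $x\notin\sigma(S)$ the matrix $M(x)$ is Hermitian. Diagonalizing it we
see that $\|F_t(x)\|_2^2=\Re\Tr F_t(x)$. Cauchy's theorem on large half-disks
then gives
\begin{equation}\label{line}
\int_\R\|F_t(x)\|_2^2\,dx=\frac\pi t\Tr G^2 .
\end{equation}

Next we move to the graph. Let $q>1$. The function $g=\|F_t\|_2^{2/q}$ is
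subharmonic in the upper half-plane, and bounded and continuous in its closure.
Hence it lies below the Poisson integral of its boundary values. It follows that
$g(x+iy)$ is at most the centered maximal function of $g|_\R$ at $x$, which in
turn is at most the mean of the two one-sided maximal functions. By the
Hardy--Littlewood theorem \cite{HL}, each one-sided maximal operator has norm at
most $q/(q-1)$ in $L^q(\R)$. Thus
\begin{equation*}
\int_\R\|F_t(x+i\delta(x))\|_2^2\,dx
\leq\Big(\frac q{q-1}\Big)^q\int_\R\|F_t(x)\|_2^2\,dx .
\end{equation*}
Letting $q\to\infty$ and using \eqref{line} we obtain
\begin{equation}\label{graph}
\int_\R\|F_t(x+i\delta(x))\|_2^2\,dx\leq\frac{\pi e}{t}\Tr G^2 .
\end{equation}

Finally, $(t-iM)^*(t-iM)\leq2(t^2+M^*M)$, and so
\begin{equation*}
\|F_t\|_2^2=\Tr\Big[M\big((t-iM)^*(t-iM)\big)^{-1}M^*\Big]
\geq\frac12\Tr\frac{M^*M}{t^2+M^*M}.
\end{equation*}
Since $\log(1+s^2)=2\int_1^\infty s^2(t^2+s^2)^{-1}t^{-1}\,dt$, this implies
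\begin{equation*}
\log\det(1+M^*M)\leq4\int_1^\infty\|F_t\|_2^2\,\frac{dt}t .
\end{equation*}
Integration in $x$ and \eqref{graph} yield \eqref{reseq}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{core}]
Write $S=\Re B$ and let $\sigma_1,\dots,\sigma_n$ be its eigenvalues. Adding two
sufficiently remote points to $E$ changes neither side of \eqref{coreeq}. So we
may assume that all $\Re\lambda_j$ and all $\sigma_j$ lie in
$I=[\min E,\max E]$. Set $\delta(x)=\dist(x,E)$ for $x\in I$ and $\delta(x)=0$
for $x\notin I$.

\emph{Step 1. A subharmonic substitute for the distance.} Let $z=x+iy$. Over each
component $(c-r,c+r)$ of $I\setminus E$ consider the square $|x-c|+|y|\leq r$,
that is, $|y|\leq\delta(x)$. Define
\begin{equation}\label{W}
W(z)=\begin{cases}
\dfrac{r^2-(x-c)^2+y^2}{r} & \text{in the square over }(c-r,c+r),\\[2mm]
2|y| & \text{outside all the squares.}
\end{cases}
\end{equation}
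The two expressions agree on the edges of the squares. Hence $W$ is Lipschitz,
and clearly $W(\overline z)=W(z)$. We claim that
\begin{equation}\label{compare}
\dist(z,E)\leq W(z)\quad\text{if }x\in I,
\qquad W(x)\leq2\dist(x,E)\quad\text{if }x\in\R .
\end{equation}
For $x\in I$ we have $\dist(z,E)^2=\delta^2+y^2$ with $\delta=\delta(x)$, so the
first inequality is obvious when $|y|\geq\delta$. Inside a square we may scale to
$r=1$. Then $W=w+y^2$ with $w=2\delta-\delta^2$, and $\delta\leq w\leq2\delta$.
This gives the second inequality. If $w\geq\frac12$, then
$W^2\geq w^2+2wy^2\geq\delta^2+y^2$. If $w<\frac12$, then $\delta<\frac12$, and
$W\geq w\geq\frac32\delta\geq\sqrt{\delta^2+y^2}$. This proves \eqref{compare}.

The function $W$ is harmonic off the polygonal lines $y=\pm\delta(x)$. As it is
Lipschitz, its distributional Laplacian is the jump of the normal derivative
across these lines times arc length. On an upper edge of a square the outer
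gradient minus the inner gradient is
\begin{equation*}
(0,2)-\frac2r\,(c-x,\;y)=\frac2r\,(x-c,\;|x-c|).
\end{equation*}
This vector points along the outer normal and has length $2\sqrt2\,|x-c|/r$,
while arc length is $\sqrt2\,dx$. On $\R\setminus I$ the jump equals $4$.
Therefore, for $\phi\in C_c^\infty(\C)$,
\begin{equation}\label{laplace}
\iint W\,\Delta\phi\,dx\,dy
=\int_\R\big[\phi(x+i\delta(x))+\phi(x-i\delta(x))\big]\,m(x)\,dx,
\end{equation}
where $m(x)=4|x-c|/r$ on $(c-r,c+r)$ and $m(x)=2$ on $\R\setminus I$. In
particular, $0\leq m\leq4$.

\emph{Step 2. A trace formula.} We treat $B$ and $B^*$ together by setting
\begin{equation*}
D(z)=\frac{\det(B-z)\det(B^*-z)}{\det(S-z)^2}
=\prod_{j=1}^n\frac{(z-\lambda_j)(z-\overline{\lambda_j})}{(z-\sigma_j)^2},
\qquad u=\log|D| .
\end{equation*}
Then $u(\overline z)=u(z)$. The measure $\Delta u/2\pi$ has unit masses at the
$\lambda_j$ and the $\overline{\lambda_j}$, and masses $-2$ at the $\sigma_j$.
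Because $\sum\Re\lambda_j=\sum\sigma_j$, we have $u=O(|z|^{-2})$ and
$\nabla u=O(|z|^{-3})$ at infinity.

We apply \eqref{laplace} to $\phi(z)=\chi(z/\rho)\,(u*\eta_\varepsilon)(z)$. Here
$\chi$ is a smooth cut-off equal to one near the origin, and $\eta_\varepsilon$
is a non-negative radial mollifier. We first let $\varepsilon\to0$. On the left
we use the continuity of $W$. On the right we use that the mollifications of
$\log|z-z_0|$ decrease to this function, which is locally integrable along the
polygonal lines. Then we let $\rho\to\infty$. The terms containing derivatives of
$\chi$ are $O(\rho^{-1})$, since $W=O(|z|)$. By the symmetry of $W$ and $u$, the
result is
\begin{equation}\label{trace}
\sum_{j=1}^nW(\lambda_j)-\sum_{j=1}^nW(\sigma_j)
=\frac1{2\pi}\int_\R u(x+i\delta(x))\,m(x)\,dx .
\end{equation}
As $m\geq0$, only an upper bound on $u$ is needed.

\emph{Step 3. A determinant inequality.} Factor $\Im B=GJG$ with
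$G=|\Im B|^{1/2}$ and $J$ Hermitian and unitary. Let $M(z)$ be as in Lemma
\ref{resolvent} and put $X=JM(z)$. For $z\notin\sigma(S)$,
\begin{equation*}
D(z)=\det(1+iX)\det(1-iX)=\det(1+X^2).
\end{equation*}
Note that the term linear in $X$ has cancelled. If $Y$ and $Z$ are $2n\times n$
matrices, $\det(Y^*Z)$ is the scalar product of the Slater determinants formed
from their columns. The Cauchy--Schwarz inequality thus gives
$|\det(Y^*Z)|^2\leq\det(Y^*Y)\det(Z^*Z)$. We choose $Y=\binom1{X^*}$ and
$Z=\binom1X$. Since $\det(1+XX^*)=\det(1+X^*X)$ and $X^*X=M^*M$, we find
\begin{equation*}
u(z)\leq\log\det\big(1+M(z)^*M(z)\big).
\end{equation*}
The right side is non-negative. By \eqref{trace}, the bound $m\leq4$ and Lemma
\ref{resolvent},
\begin{equation*}
\sum_{j=1}^nW(\lambda_j)\leq\sum_{j=1}^nW(\sigma_j)
+\frac4{2\pi}\cdot4\pi e\Tr G^2
=\sum_{j=1}^nW(\sigma_j)+8e\,\|\Im B\|_1 .
\end{equation*}
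Together with \eqref{compare} this proves \eqref{coreeq}.
\end{proof}

We can now give the

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $A$ and $K$ are matrices. Lidskii's theorem
\cite[Sec.~III.4]{Bh} says that the decreasingly ordered eigenvalues of $A$ and
of $A+\Re K$ differ in $\ell^1$ by at most $\|\Re K\|_1$. Hence Lemma \ref{core}
with $E=\sigma(A)$ gives, for the sum over all eigenvalues of $A+K$,
\begin{equation}\label{matrix}
\sum_j\dist(\lambda_j,\sigma(A))\leq2\|\Re K\|_1+8e\|\Im K\|_1\leq24\|K\|_1 .
\end{equation}

In the general case we start as in \cite{FLLS}. If a number occurs $k$ times
among $\lambda_1,\dots,\lambda_N$, its generalized eigenspace contains a
$B$-invariant subspace of dimension $k$. Let $\mathcal M$ be the sum of these
subspaces and $P$ the orthogonal projection onto $\mathcal M$. By Schur's theorem
$\mathcal M$ has an orthonormal basis $\varphi_1,\dots,\varphi_N$, lying in the
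domain of $A$, with
\begin{equation}\label{schur}
(B-\lambda_j)\varphi_j\in{\rm span}\{\varphi_1,\dots,\varphi_{j-1}\}.
\end{equation}
The operator $KP$ has rank at most $N$, and $s_j(KP)\leq s_j(K)$. It is therefore
enough to bound the left sides of \eqref{main1} and \eqref{main2} by
$24\|KP\|_1$ and $2\|KP\|_2^2$, respectively.

Take increasing finite non-empty sets $E_\nu\subset\sigma(A)$ whose union is
dense in $\sigma(A)$. Let $g_\nu(t)$ be the point of $E_\nu$ nearest to $t$ (the
smaller one in case of a tie), and put
\begin{equation*}
A_\nu=g_\nu(A),\qquad K_\nu=BP-A_\nu P=KP+(A-A_\nu)P .
\end{equation*}
On $\sigma(A)$ we have $g_\nu(t)\to t$ and $|g_\nu(t)-t|\leq|g_1(t)-t|$. By
dominated convergence, $A_\nu\varphi_j\to A\varphi_j$ for each $j$, and thus
$\|K_\nu-KP\|_1\to0$.

Let $\mathcal H_\nu$ be spanned by the images of $\mathcal M$ under the finitely
many spectral projections of $A_\nu$. This space is finite-dimensional, contains
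$\mathcal M$, and is invariant under $A_\nu$ and $K_\nu$. On $\mathcal M$ the
operator $A_\nu+K_\nu$ coincides with $B$. So $\lambda_1,\dots,\lambda_N$ occur,
with multiplicity, among the eigenvalues of $A_\nu+K_\nu$ in $\mathcal H_\nu$.
The spectrum of $A_\nu$ in $\mathcal H_\nu$ is contained in $\sigma(A)$. Applying
\eqref{matrix} in $\mathcal H_\nu$ we get
\begin{equation*}
\sum_{j=1}^N\dist(\lambda_j,\sigma(A))\leq24\|K_\nu\|_1 ,
\end{equation*}
and \eqref{main1} follows as $\nu\to\infty$.

For \eqref{main2} we use
$\dist(\lambda_j,\sigma(A))\leq\|(A-\lambda_j)\varphi_j\|$. By \eqref{schur}, the
part of $(A-\lambda_j)\varphi_j$ orthogonal to $\varphi_1,\dots,\varphi_{j-1}$
has norm at most $\|K\varphi_j\|$. For $k<j$ we have $(\varphi_j,B\varphi_k)=0$,
so the component along $\varphi_k$ has modulus
$|(\varphi_j,A\varphi_k)|=|(\varphi_j,K\varphi_k)|$. Consequently
\begin{equation*}
\sum_{j=1}^N\dist(\lambda_j,\sigma(A))^2
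\leq\sum_{j=1}^N\|K\varphi_j\|^2+\sum_{k<j\leq N}|(\varphi_j,K\varphi_k)|^2
\leq2\|KP\|_2^2 . \qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{sums}]
Let $\tau\geq0$ and $d_j=\dist(\lambda_j,\sigma(A))$. Applying \eqref{main1} to
finite families of eigenvalues with $d_j>\tau$ we obtain
\begin{equation*}
\sum_j(d_j-\tau)_+\leq\sum_j(24s_j(K)-\tau)_+ .
\end{equation*}
The choice $\tau=0$ is the case $\gamma=1$. For $\gamma>1$ we multiply by
$\tau^{\gamma-2}$ and integrate over $\tau>0$, as in the Aizenman--Lieb argument
used in \cite{FLLS}. This gives $C_\gamma=24^\gamma$. The same reasoning, applied
to \eqref{main2} with $\gamma/2$ in place of $\gamma$, gives
$C_\gamma=2^{\gamma/2}$ for $\gamma\geq2$.

For part 2, let $R_0=(H_0+\omega)^{-1}$ and write $V=v_1v_2$ with
$|v_1|=|v_2|=|V|^{1/2}$. Since $U\geq0$, the kernel of $R_0$ lies between $0$ and
$e^{-\sqrt\omega|x-y|}/(2\sqrt\omega)$. Hence
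\begin{equation*}
\|v_2R_0v_1\|_2\leq\frac1{2\sqrt\omega}\int|V|\,dx\leq\frac12,
\qquad
\|R_0v_1\|_2^2=\|v_2R_0\|_2^2\leq\frac1{4\omega^{3/2}}\int|V|\,dx .
\end{equation*}
It follows that $R=(H_0+V+\omega)^{-1}$ exists and that
\begin{equation*}
R-R_0=-R_0v_1(1+v_2R_0v_1)^{-1}v_2R_0,
\qquad \|R-R_0\|_1\leq\frac1{2\omega^{3/2}}\int|V|\,dx .
\end{equation*}
The numbers $(\lambda_j+\omega)^{-1}$ are eigenvalues of $R$ with the same
algebraic multiplicities. For $t\in\sigma(H_0)$,
\begin{equation*}
\Big|\frac1{\lambda_j+\omega}-\frac1{t+\omega}\Big|
\geq\frac{|\lambda_j-t|}{|\lambda_j+\omega|\,(|\lambda_j+\omega|+|\lambda_j-t|)}
\geq\frac{d_j}{(\omega+|\lambda_j|+d_j)^2},
\end{equation*}
where now $d_j=\dist(\lambda_j,\sigma(H_0))$. The numbers $(t+\omega)^{-1}$ are
dense in $\sigma(R_0)$, so \eqref{schr} follows from part 1 with $A=R_0$, $B=R$
and $\gamma=1$.
\end{proof}


\section{Proof of Theorem \ref{zeros}}

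As in \cite{H2}, we realize the zeros as eigenvalues of a rank one perturbation.
For part 1, let $A$ be multiplication by $t$ in $L^2(\R,|\mu|)$ and let $Kf$ be
the constant function $\int f\,d\mu$. Then $\sigma(A)=\supp\mu$ and
$\|K\|_1=\|\mu\|$. Let $z\notin\supp\mu$ be a zero of order $k$ and put
$f_l(t)=(t-z)^{-l}$. The vanishing to order $k$ means that $\int f_1\,d\mu=-1$
and $\int f_l\,d\mu=0$ for $2\leq l\leq k$. Hence
\begin{equation*}
(A+K-z)f_1=0,\qquad(A+K-z)f_l=f_{l-1}\quad(2\leq l\leq k).
\end{equation*}
So $z$ is an eigenvalue of $A+K$ of algebraic multiplicity at least $k$, and
\eqref{zeros1} follows from \eqref{main1}.

We turn to part 2. If $\supp\mu=\T$, then \eqref{zeros2} is the Blaschke
condition, which holds because $h$ belongs to the Hardy class $H^q$ for $q<1$.
Otherwise $h$ is analytic in the connected set $\C\setminus\supp\mu$, and we can
choose $a\in\T\setminus\supp\mu$ with $h(a)\neq0$. The map
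$\psi(w)=i(a+w)/(a-w)$ sends $\T\setminus\{a\}$ onto $\R$, and
\begin{equation}\label{moebius}
\psi(\zeta)-\psi(w)=\frac{2ia\,(\zeta-w)}{(a-\zeta)(a-w)} .
\end{equation}
For $\zeta\in\supp\mu$ and $|w|<1$ this gives
\begin{equation*}
\frac1{1-\overline\zeta w}-\frac1{1-\overline\zeta a}
=\frac{2ia\zeta}{(a-\zeta)^2}\,\frac1{\psi(\zeta)-\psi(w)} .
\end{equation*}
Therefore $h(w)/h(a)=1+\int(t-\psi(w))^{-1}d\tilde\mu(t)$, where $\tilde\mu$ is
the image under $\psi$ of the finite measure
$2ia\zeta\,h(a)^{-1}(a-\zeta)^{-2}\,d\mu(\zeta)$. Its support is
$\psi(\supp\mu)$. By \eqref{moebius}, $|\zeta-w|\leq2|\psi(\zeta)-\psi(w)|$ for
these $\zeta$ and $w$. Part 1 now yields
\begin{equation*}
\sum_j\dist(w_j,\supp\mu)\leq48\,\|\tilde\mu\|
=\frac{96}{|h(a)|}\int_\T\frac{d|\mu|(\zeta)}{|a-\zeta|^2}<\infty ,
\end{equation*}
which is \eqref{zeros2}. \qed


\end{document}
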